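\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tv}{\mathrm{TV}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cT}{\mathcal T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}
\title[Sharp mixing of the upper triangular matrix walk]{Sharp mixing of the upper triangular matrix walk over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

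\begin{abstract}
We consider the walk on $n\times n$ unipotent upper triangular matrices over $\F_q$ which adds a uniform multiple of a random row to the row above it. We show that its mixing time has order $n^2$ uniformly in $q$, as conjectured by Peres and Sly, and that there is cutoff at $2n^2$ whenever $q\to\infty$, however slowly. For each fixed $q$, including $q=2$, we locate the mixing time within a factor of $2$. The proof combines a second moment bound in terms of ranks with a comparison to the asymmetric exclusion process.
\end{abstract}

\maketitle

\section{Introduction}

Let $q$ be a prime power, let $n\ge2$, and let $G_n(q)$ be the group of $n\times n$ upper triangular matrices over $\F_q$ with unit diagonal. We study the walk which at each step picks $i\in\{1,\dots,n-1\}$ and $a\in\F_q$ uniformly, and adds $a$ times row $i+1$ to row $i$. Write $d(k)$ for the total variation distance between its law after $k$ steps and the uniform law $\pi$, and put $\tmix(\epsilon)=\min\{k:d(k)\le\epsilon\}$. Peres and Sly~\cite{PS} proved for prime $q$ that the mixing time is $O(n^2\log q)$, and conjectured that its order is $n^2$ for all $q$. We prove this conjecture and find the leading constant for large $q$.

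\begin{maintheorem}\label{t:main}
There is an absolute constant $C$ such that $\tmix(1/4)\le Cn^2$ for all $n$ and $q$. Moreover, for each fixed $\epsilon\in(0,1)$,
\[
(2-o(1))\,n^2\le \tmix(\epsilon)\le\big(2+Cq^{-1/6}+o(1)\big)\,n^2
\]
as $n\to\infty$, uniformly in $q$.
\end{maintheorem}

In particular the walk has cutoff at $2n^2$ along every sequence $q=q(n)\to\infty$.

\subsection{Background}

There is a companion walk in which the multiplier $a$ is $\pm1$. For $q=2$ the two walks differ only by laziness. The companion walk was analyzed for fixed $n$ by Diaconis and Saloff-Coste~\cite{DSC}, and for growing $n$ by Stong~\cite{Stong}, by Arias-Castro, Diaconis and Stanley~\cite{ADS}, and by Nestoridi and Sly~\cite{NS}.

For uniform multipliers, Pak~\cite{Pak} proved a bound of $O(n^{5/2})$ when $q$ exceeds a power of $n$ (it suffices that $q>2n^3$). Coppersmith and Pak~\cite{CP} improved this to $O(n^2)$ in that range. The theorem of Peres and Sly gives the same order for fixed $q$. To our knowledge, theirs was the best bound between these two regimes.

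Less is known about cutoff. A single column evolves as an East model, for which Ganguly, Lubetzky and Martinelli~\cite{GLM} proved cutoff. Ganguly and Martinelli~\cite{GM} extended this to boundedly many columns. They asked about the whole matrix, and their simulations of the rank of a corner block suggested that it mixes strictly later than one column. The cutoff theorem of Hermon, Huang and Salez~\cite{HHS} for nilpotent groups assumes a bound on the number of generators which fails here.

Our second result shows that, for fixed $q$, corner ranks determine the mixing time up to a factor of $2$. Run the walk on matrices indexed by $\Z$, updating each row at rate $1$. The rank of the block with rows $\le0$ and columns $>0$ grows at a deterministic asymptotic rate $\gamma(q)$; see~\eqref{e:gamma}.

\begin{maintheorem}\label{t:fixed}
Fix $q$ and $\epsilon\in(0,1)$. Then $\gamma(q)>0$, we have $\frac{q-2}{4q}\le\gamma(q)\le\frac{q-1}{4q}$, and
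\[
\frac1{2\gamma(q)}\le\liminf_{n\to\infty}\frac{\tmix(\epsilon)}{n^2}
\le\limsup_{n\to\infty}\frac{\tmix(\epsilon)}{n^2}\le\frac1{\gamma(q)} .
\]
\end{maintheorem}

We expect the lower bound to be sharp. However, we do not prove cutoff for any fixed $q$, and that question remains open. At the other extreme, for very large $q$, we obtain the cutoff profile.

\begin{maintheorem}\label{t:profile}
If $q/n^2\to\infty$, then for every real $\theta$,
\[
d\big(\lfloor 2n^2+2^{1/3}\theta n^{4/3}\rfloor\big)\to1-F_{\mathrm{GOE}}(\theta),
\]
where $F_{\mathrm{GOE}}$ is the GOE Tracy--Widom distribution function.
\end{maintheorem}

Our starting point is an observation from~\cite{PS}. Given the rest of the randomness, the last column is a linear function of the multipliers used in row $n-1$, so it is uniform once a certain family of vectors spans. We apply this to two independent copies of the walk and bound the probability that they coincide. The two families then only need to span jointly, which can halve the time required. The main step is an induction which builds up the matrix by adding rows and columns in either order. It reduces mixing to a lower bound on one rank attached to the two copies, and Theorem~\ref{t:fixed} follows at once. To obtain the constant $2$, we show that for large $q$ the contributions of the two copies to this rank barely overlap.

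\subsection{The exclusion process}

We estimate ranks by comparing them with height functions of the asymmetric simple exclusion process. A link between the walk and exclusion processes already appears in~\cite{CP}. For walks on $GL_n(q)$ that are invariant under a Borel subgroup, the corner ranks form an exact Markov chain described by the Hecke algebra, and the exclusion process is a chain of this kind~\cite{Buf,DR,DRS}. Our walk lacks this invariance, but an inequality survives. The picture of a corner rank as a subadditive growing height is familiar from the study of entanglement in random circuits~\cite{NRVH}.

The comparison also bears on the simulations of~\cite{GM}. A column mixes once its highest nonzero entry reaches the top~\cite{GLM,GM}, and by Lemma~\ref{l:compare} this entry has speed at least $1-2/q$. For $q\ge4$ we have $\frac q{q-2}<\frac{2q}{q-1}$, so Theorem~\ref{t:fixed} shows that the whole matrix does mix strictly later than one column.

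\section{Preliminaries}

We work in continuous time and on all of $\Z$. Each $i\in\Z$ has a rate $1$ Poisson clock, and each ring carries an independent uniform \emph{multiplier} $a\in\F_q$. A ring of clock $i$ stands for the matrix $\Id+aE_{i,i+1}$. Let $X_{s,t}$ be the product of these matrices over the rings in $(s,t]$, with later factors on the left, and let $X_t=X_{0,t}$. Let $\cT$ be the $\sigma$-algebra generated by the ring times.

Up to any time $T$, infinitely many clocks in each direction are silent, and these cut the matrices into finite diagonal blocks. Given $\cT$ and $T$, we always restrict to a finite interval containing $[-n,2n]$ and delimited by silent clocks. All linear algebra below is therefore finite dimensional.

For an interval $I$, write $g^I$ for the corresponding diagonal block of $g$. This is multiplicative on upper triangular matrices, so $X_t^{[1,n]}$ is our walk with steps taken at rate $n-1$. Put
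\[
\bar d_n(T)=\E\,\big\|\P(X_T^{[1,n]}\in\cdot\mid\cT)-\pi\big\|_\tv .
\]
This is nonincreasing in $T$ and nondecreasing in $n$. We return to discrete time using
\begin{align}
d(\lceil nT\rceil)&\le2\bar d_n(T),\label{e:discUp}\\
d(k)&\ge\big\|\P(X_T^{[1,n]}\in\cdot)-\pi\big\|_\tv-\P\big(\mathrm{Poisson}((n-1)T)<k\big).\label{e:discLow}
\end{align}
The second bound holds because $d$ is nonincreasing. For the first, let $\delta(k)\ge d(k)$ be the expected distance to $\pi$ after $k$ steps, conditionally on the rows chosen. Then $\delta$ is nonincreasing and $\bar d_n(T)=\E\,\delta(\mathrm{Poisson}((n-1)T))$. Finally, a Poisson variable of mean $\lambda$ is at most $\lceil\lambda\rceil$ with probability at least $1/2$.

Let $F_y$ be the space of column vectors supported on $(y,\infty)$. The \emph{pivots} of a subspace $V$ are the positions that occur as the first nonzero coordinate of a vector in $V$. Let $\ell(V)$ be the number of pairs $i<k$ such that $i$ is a pivot and $k$ is not. Then $V$ has a unique \emph{echelon basis}: the vector with pivot $i$ has first nonzero entry $1$ at $i$ and vanishes at the other pivots. Its entries at later nonpivots are arbitrary, so exactly $q^{\ell(V)}$ subspaces have the same pivots as $V$.

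For an invertible matrix $g$, let $r_{z,y}(g)$ be the rank of its block with rows $\le z$ and columns $>y$. This is the number of pivots of $gF_y$ that are at most $z$. Write $r_y=r_{y,y}$. Since $r_y(g)$ is the codimension in $F_y$ of $\{v\in F_y:gv\in F_y\}$, we have $r_y(gg')\le r_y(g)+r_y(g')$. Also $r_0(X_{s,t})$ is at most the number of rings of clock $0$ in $(s,t]$. By Kingman's subadditive ergodic theorem there is a constant $\gamma(q)$ such that
\begin{equation}\label{e:gamma}
r_0(X_t)/t\to\gamma(q)\quad\text{in probability.}
\end{equation}

Let $\sigma_g(z)$ be the least $k$ such that row $z$ of $g$, plus some combination of earlier rows, vanishes after position $k$. Then
\[
r_{z,y}(g)=\#\{i\le z:\sigma_g(i)>y\},
\]
and so $\sigma_g$ is a permutation. We call these counts the \emph{heights} of the permutation, and write $\sigma\preceq\sigma'$ if every height of $\sigma$ is at most the corresponding height of $\sigma'$. This is the Bruhat order. Its minimum is the identity, its maximum is the reversal, and the number of inversions is increasing for it~\cite[Chapter~2]{BB}. Let $\ell(g)$ be the number of inversions of $\sigma_g$.

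\subsection{Comparison with exclusion processes}

The \emph{$p$-shuffle} acts on permutations. When clock $z$ rings, it puts $\sigma(z)$ and $\sigma(z+1)$ in decreasing order with probability $p$, and in increasing order otherwise. For each $y$ the set $\{i:\sigma(i)>y\}$ then performs an exclusion process, with jumps to the left at rate $p$ and to the right at rate $1-p$. The $1$-shuffle is the oriented swap process of~\cite{AHR}.

\begin{lemma}\label{l:compare}
Fix an invertible matrix $g$, a finite sequence of rings, and $p\le1-1/q$. Let $X$ be the corresponding product with uniform multipliers. Let $\sigma^p$ and $\sigma^1$ be the results of the $p$-shuffle and the $1$-shuffle started from $\sigma_g$ and run along the same rings. These can be coupled so that
\[
\sigma^p\preceq\sigma_{Xg}\preceq\sigma^1 .
\]
The upper bound persists if the $1$-shuffle ignores the rings with multiplier $0$.
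\end{lemma}

\begin{proof}
Fix $y$ and let $h(z)$ be the current value of $r_{z,y}$. A ring of clock $z$ changes only $h(z)$, and the new value is one of
\[
h^-=\max\{h(z-1),\,h(z+1)-1\},\qquad h^+=\min\{h(z-1)+1,\,h(z+1)\}.
\]
The $p$-shuffle chooses $h^+$ for all $y$ with probability $p$, and otherwise chooses $h^-$ for all $y$. Both $h^-$ and $h^+$ are nondecreasing in $h(z-1)$ and $h(z+1)$. It therefore suffices to show that, for all but at most one multiplier $a$, the walk chooses $h^+$ for all $y$.

Let $L_y\subseteq\F_q^2$ be the space of coefficient pairs for which the combination of rows $z$ and $z+1$, restricted to the columns $>y$, lies in the span of the earlier rows so restricted. We have $h^-\ne h^+$ only if $L_y$ is a line, and then the new value is $h^+$ unless $(1,a)\in L_y$. The spaces $L_y$ increase with $y$, so all those which are lines coincide. A line contains at most one point $(1,a)$.
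\end{proof}

The comparison gives a pointwise bound on transition probabilities.

\begin{lemma}\label{l:point}
Let $X$ be the product along any fixed finite sequence of rings, with uniform multipliers. For every $g\in G_n(q)$ and every subspace $V$,
\[
\P(X^{[1,n]}=g)\le(q-1)^{-\ell(g)},\qquad \P(XF_y=V)\le(q-1)^{-\ell(V)}.
\]
\end{lemma}

\begin{proof}
The matrix $X^{-1}$ is the product along the reversed sequence, again with uniform multipliers. Take $p=1-1/q$ and work on $[1,n]$. If $X^{-1}g=\Id$, then by Lemma~\ref{l:compare} the coupled $p$-shuffle along the reversed sequence takes $\sigma_g$ to the identity. Each update of this shuffle is reversible for the weights $(q-1)^{\#\text{inversions}}$. So this event has probability $(q-1)^{-\ell(g)}$ times the probability that the shuffle along the original sequence takes the identity to $\sigma_g$. This proves the first bound.

For the second, write $V=gF_y$ with $g$ invertible. Apply the same argument to the event $X^{-1}V=F_y$ and the exclusion process started from the pivots of $V$, whose reversible weights are $(q-1)^{\ell(V)}$.
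\end{proof}

We use two known results. Fix $p\in(1/2,1]$ and put $\nu=2p-1$.

The first is the hydrodynamic limit~\cite{Rost,BF,Rez}. Start the exclusion process on $\Z$ with particles on the positive integers. For $|x|\le\nu$, the number of particles at positions $\le xt$ at time $t$, divided by $t$, tends in probability to $(\nu+x)^2/(4\nu)$. Heights are Lipschitz, so the convergence is uniform in $x$. By Lemma~\ref{l:compare}, if $1-1/q\ge p$ then for each $y$, with probability tending to $1$ as $t\to\infty$,
\begin{equation}\label{e:hydro}
\frac{\nu t}4+\frac u2-o(t)\le r_{y+u,y}(X_t)\le\frac t4+\frac u2+\frac{u^2}{4t}+o(t)
\end{equation}
for all integers $0\le u\le\nu t$. The upper bound holds for every $q$.

The second is the theorem of Labb\'e and Lacoin~\cite[Theorem~1]{LL} that the $p$-shuffle on $[1,n]$ has cutoff at time $2n/\nu$. In equilibrium, the number of pairs that are not inverted is a sum of $n$ truncated geometric variables and has mean $O(n)$. By Lemma~\ref{l:compare}, if $1-1/q\ge p$ and $c>2/\nu$ is fixed, then
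\begin{equation}\label{e:sorted}
\P\Big(\ell\big(X_{cn}^{[1,n]}\big)\ge\tbinom n2-n^{3/2}\Big)\to1 .
\end{equation}
Both \eqref{e:hydro} and \eqref{e:sorted} are uniform in $q$, since the processes we compare with depend only on $p$.

\section{Proof of Theorem~\ref{t:fixed}}

Fix a time $T$ and write $X=X_T$. Let $X'$ be a second copy with the same ring times and independent multipliers. Primes always refer to this copy. Define
\[
B=\big\{\big(v_{[1,n]},(Xv)_{[1,n]}\big): v\in F_0,\ Xv\in F_0\big\}\subseteq\F_q^n\times\F_q^n,
\]
where a subscript denotes restriction of coordinates, and put
\[
\Omega=r_n(X)+r_n(X')-\dim(B\cap B').
\]
The following bound holds for every realization of the ring times.

\begin{proposition}\label{p:collision}
For every integer $K\ge1$,
\[
|G_n(q)|\;\P\big(X^{[1,n]}=X'^{[1,n]},\ \Omega\ge n+K\bigm|\cT\big)\le(1+q^{-K})^n .
\]
\end{proposition}

To prove it we view each diagonal block as a linear system with inputs and outputs. Condition on $\cT$. Let $I=[i,x]\subseteq[1,n]$, let $v\in\F_q^I$, and let $u$ be a vector with one entry for each ring of clock $x$. Starting from $v$, go through the rings in order as follows.
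\begin{itemize}
\item At a ring of one of the clocks $i,\dots,x-1$, apply the usual row operation.
\item At a ring of clock $x$, add the next entry of $u$ to coordinate $x$.
\item At a ring of clock $i-1$, record the value of coordinate $i$.
\end{itemize}
The final vector is $X^Iv+C_Iu$ and the record is $R_Iv+D_Iu$, for matrices $C_I,R_I,D_I$. These matrices depend only on the multipliers of the clocks $i,\dots,x-1$. For the pair of copies put
\[
\mathbf R_I=\begin{pmatrix}R_I\\R_I'\end{pmatrix},\qquad
\mathbf D_I=\begin{pmatrix}D_I&0\\0&D_I'\end{pmatrix},\qquad
\mathbf C_I=\begin{pmatrix}C_I&-C_I'\end{pmatrix},
\]
\[
\mathbf M_I=\begin{pmatrix}\mathbf R_I&\mathbf D_I\\X^I-X'^I&\mathbf C_I\end{pmatrix}.
\]
The single number $\Omega$ controls all of these matrices.

\begin{lemma}\label{l:monotone}
For every interval $I\subseteq[1,n]$ we have $\rank\mathbf M_I\ge|I|+\Omega$.
\end{lemma}

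\begin{proof}
On the space of pairs $(v,v')\in F_0\times F_0$ with $v_{[1,n]}=v'_{[1,n]}$, define
\[
\Phi(v,v')=\big((Xv)_{\le0},\ (X'v')_{\le0},\ (Xv-X'v')_{[1,n]}\big).
\]
The domain has dimension $n+2\dim F_n$. The map $(v,v')\mapsto(v_{[1,n]},(Xv)_{[1,n]})$ sends $\ker\Phi$ onto $B\cap B'$. Its kernel on $\ker\Phi$ consists of the pairs with $v,v',Xv,X'v'\in F_n$, and has dimension $2\dim F_n-r_n(X)-r_n(X')$. Hence $\rank\Phi=n+\Omega$.

Let $I=[i,x]$. Restrict $\Phi$ to pairs vanishing on $[1,i-1]$, and discard the output coordinates $x+1,\dots,n$. This lowers the rank by at most $n-|I|$. We claim that the resulting map factors through $\mathbf M_I$. Indeed, as $v$ evolves into $Xv$, the amounts added to coordinate $x$ form a vector $u$ which is linear in $v$. The coordinates before $i$ start at zero, so $(Xv)_{<i}$ is a linear function of the record $R_Iv_I+D_Iu$. The same holds for the second copy. Thus all remaining outputs are linear functions of $\mathbf M_I(v_I,u,u')$, and $\rank\mathbf M_I\ge n+\Omega-(n-|I|)$.
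\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:collision}]
All expectations are conditional on $\cT$. Let $\cG_I$ be the event that $X^I=X'^I$ and that $\rank\mathbf M_J\ge|J|+n+K$ for all intervals $J\subseteq I$. It depends only on the multipliers of the clocks inside $I$, and it implies $\cG_J$ for $J\subseteq I$. By Lemma~\ref{l:monotone}, it suffices to bound the probability of $\cG_{[1,n]}$. For $|I|=m$ put
\[
f_I=m-\rank\mathbf R_I,\qquad c_I=m-\rank\mathbf C_I,
\]
\[
Z_I(\alpha,\beta)=q^{\binom m2}\,\E\big[q^{\alpha f_I+\beta c_I};\,\cG_I\big],
\qquad
z_m=\max_{|I|=m}\max\big\{Z_I(n-m,0),\,Z_I(0,n-m)\big\}.
\]
We must show that $z_n\le(1+q^{-K})^n$.

If $I=\{i\}$ and $\cG_I$ holds, then $\rank\mathbf M_I>1$, so clocks $i-1$ and $i$ both ring. Then $f_I=c_I=0$. Thus $z_1\le1$.

Now let $I=[i,x]$ have length $m<n$, and put $\alpha=n-m-1$. On $\cG_I$ the lower left block of $\mathbf M_I$ vanishes, so the number
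\[
\rho=\rank\mathbf M_I-\rank\mathbf R_I-\rank\mathbf C_I
\]
is the dimension of $\mathbf D_I(\ker\mathbf C_I)$ modulo $\im\mathbf R_I$. Transposing, it is also the dimension of $\mathbf D_I^{\mathsf T}(\ker\mathbf R_I^{\mathsf T})$ modulo $\im\mathbf C_I^{\mathsf T}$. Moreover, on $\cG_I$,
\begin{equation}\label{e:rho}
\rho\ge(m+n+K)-2m\ge\alpha+K .
\end{equation}

\emph{Adding a column.} Suppose that $x<n$, and let $I^+=[i,x+1]$. Let $a,a'$ be the vectors of multipliers of clock $x$ in the two copies. Then $\mathbf a=(a,a')$ is uniform and independent of the multipliers inside $I$. Starting the system on $I^+$ from the last basis vector feeds the input $a$ into the system on $I$. Therefore
\[
X^{I^+}=\begin{pmatrix}X^I&C_Ia\\0&1\end{pmatrix},\qquad
\mathbf R_{I^+}=\begin{pmatrix}\mathbf R_I&\mathbf D_I\mathbf a\end{pmatrix}.
\]
Condition on the multipliers inside $I$, and suppose that $\cG_I$ holds. The event $\cG_{I^+}$ requires $\mathbf C_I\mathbf a=0$, which has probability $q^{c_I-m}$. Given this, $\mathbf a$ is uniform on $\ker\mathbf C_I$, so $\mathbf D_I\mathbf a\in\im\mathbf R_I$ with probability $q^{-\rho}$. In that case $f_{I^+}=f_I+1$, and otherwise $f_{I^+}=f_I$. By \eqref{e:rho},
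\begin{equation}\label{e:column}
Z_{I^+}(\alpha,0)\le(1+q^{-K})\,Z_I(\alpha,1).
\end{equation}

\emph{Adding a row.} Suppose that $i>1$, and let $I^-=[i-1,x]$. Let $b,b'$ be the vectors of multipliers of clock $i-1$, and put $\mathbf b=(b,-b')$. Then
\[
X^{I^-}=\begin{pmatrix}1&b^{\mathsf T}R_I\\0&X^I\end{pmatrix},\qquad
\mathbf C_{I^-}=\begin{pmatrix}\mathbf b^{\mathsf T}\mathbf D_I\\ \mathbf C_I\end{pmatrix}.
\]
The event $\cG_{I^-}$ requires $\mathbf b^{\mathsf T}\mathbf R_I=0$, which has probability $q^{f_I-m}$. Given this, $c_{I^-}=c_I+1$ with probability $q^{-\rho}$, and otherwise $c_{I^-}=c_I$. Hence
\begin{equation}\label{e:row}
Z_{I^-}(0,\alpha)\le(1+q^{-K})\,Z_I(1,\alpha).
\end{equation}

The right sides of \eqref{e:column} and \eqref{e:row} involve both $f_I$ and $c_I$. We separate them by convexity:
\[
q^{\alpha f+c}\le\frac{\alpha}{\alpha+1}\,q^{(\alpha+1)f}+\frac1{\alpha+1}\,q^{(\alpha+1)c}.
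\]
Since $\alpha+1=n-m$, this gives $Z_I(\alpha,1)\le z_m$, and likewise $Z_I(1,\alpha)\le z_m$. Every interval of length $m+1$ arises both as an $I^+$ and as an $I^-$. Therefore $z_{m+1}\le(1+q^{-K})z_m$, and the proposition follows.
\end{proof}

We convert this into a mixing criterion by a truncated second moment. In the next statement $T$ and $q$ may depend on $n$.

\begin{corollary}\label{c:criterion}
Let $\cH$ be an event determined by the ring times and the first set of multipliers, with $\P(\cH)\to1$ as $n\to\infty$. Let $\cH'$ be the same event for the second copy, and put $K=\lceil\sqrt n\,\rceil$. Suppose that, uniformly in the ring times,
\begin{equation}\label{e:bad}
|G_n(q)|\;\P\big(X^{[1,n]}=X'^{[1,n]},\ \cH\cap\cH',\ \Omega<n+K\bigm|\cT\big)\to0 .
\end{equation}
Then $\bar d_n(T)\to0$.
\end{corollary}

\begin{proof}
Let $\mu(g)=\P(X^{[1,n]}=g,\ \cH\mid\cT)$, and let $1-\kappa$ be its total mass. By Proposition~\ref{p:collision} and \eqref{e:bad}, we have $|G_n(q)|\sum_g\mu(g)^2\le1+o(1)$. Therefore
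\[
\sum_g\pi(g)\Big(\frac{\mu(g)}{\pi(g)}-1\Big)^2\le2\kappa+o(1).
\]
By Cauchy--Schwarz, the conditional law of $X^{[1,n]}$ is within $\kappa+\sqrt{2\kappa+o(1)}$ of $\pi$. Now take expectations and use $\E\kappa\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fixed}]
Write $\gamma=\gamma(q)$. For $q\ge3$, the bound $\gamma\ge\frac{q-2}{4q}$ is \eqref{e:hydro} with $p=1-1/q$. By the last assertion of Lemma~\ref{l:compare}, the upper comparison process may be run at rate $1-1/q$, which gives $\gamma\le\frac{q-1}{4q}$.

For the lower bound on the mixing time, let $y=\lfloor n/2\rfloor$ and $T=cn$ with $c\gamma<1/2$. By \eqref{e:gamma}, with probability tending to $1$,
\[
r_y(X_T^{[1,n]})\le r_y(X_T)\le(c\gamma+o(1))\,n .
\]
Under $\pi$ the same corner is a uniform $y\times(n-y)$ matrix. Its left kernel has expected size at most $2$, so its rank is at most $y-k$ with probability at most $2q^{-k}$. Thus the distance to $\pi$ at time $T$ tends to $1$, and \eqref{e:discLow} gives the lower bound. If $\gamma(2)$ were $0$, this argument would apply for every $c$, contradicting the $O(n^2)$ bound of~\cite{PS}. So $\gamma>0$ in all cases.

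For the upper bound, note that the space $\{(v_{[1,n]},(Xv)_{\le n}):v\in F_0\}$ has dimension $n+r_n(X)$. Its projection to $(Xv)_{\le0}$ has rank $r_0(X)$ and kernel $B$. Hence $\dim B=n+r_n(X)-r_0(X)$, and
\[
\Omega\ge r_0(X)+r_n(X')-n .
\]
Take $T=cn$ with $c\gamma>1$, and let $\cH$ be the event that $r_0(X)$ and $r_n(X)$ are both at least $n+K$. Then $\P(\cH)\to1$ by \eqref{e:gamma}, and the event in \eqref{e:bad} is empty. So $\bar d_n(cn)\to0$, and \eqref{e:discUp} completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{t:main}}

The preceding proof bounded $\dim(B\cap B')$ by $\dim B$, which is about $n$. For large $q$ we show that the intersection is much smaller.

\begin{proposition}\label{p:large}
Fix $0<\eta\le1/25$. Then $\bar d_n((2+25\eta)n)\to0$ as $n\to\infty$, uniformly over $q\ge\eta^{-6}$.
\end{proposition}

Throughout the proof $n$ is large in terms of $\eta$. Put
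\[
T=(2+25\eta)n\le3n,\qquad s=\eta n,\qquad w=\lfloor\eta^2n\rfloor,\qquad j=\lceil5\eta^3n\rceil .
\]
Split off a short layer at each end of the time interval by writing
\[
X=A_3A_2A_1,\qquad A_1=X_{0,s},\quad A_2=X_{s,T-s},\quad A_3=X_{T-s,T}.
\]
Let $\cY$ be the set of multiples of $w$ in $[0,n-w]$. Call a subspace \emph{regular at $y$} if
\begin{itemize}
\item its pivots agree with those of $F_y$ outside $(y-n,y+n]$, and
\item for $y\le z\le y+w$, it has at most $\frac12(y+w-z)+\frac12\eta^3n$ pivots in $(z,y+w]$.
\end{itemize}
Let $\cH$ be the event that all of the following hold.
\begin{enumerate}
\item[(H1)] $r_n(X)\ge(\frac12+6\eta)n$.
\item[(H2)] For all $y\in\cY$, \ $r_y(A_1)+r_y(A_2)+r_y(A_3)-r_y(X)\le2\eta^6n$.
\item[(H3)] For all $y\in\cY$, both $A_1^{-1}F_y$ and $A_3F_y$ are regular at $y$.
\item[(H4)] Both $X_{0,T-s}^{[1,n]}$ and $X_{s,T}^{[1,n]}$ have $\ell\ge\binom n2-n^{3/2}$.
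\end{enumerate}

\begin{lemma}\label{l:good}
We have $\P(\cH)\to1$, uniformly over $q\ge\eta^{-6}$.
\end{lemma}

\begin{proof}
Take $p=1-\eta^6$, so that $\nu=1-2\eta^6$, and note that $|\cY|$ is bounded. By \eqref{e:hydro}, (H1) holds with probability tending to $1$ because $\nu T/4>(\frac12+6.1\eta)n$. The same is true of (H2), because $(1-\nu)T/4\le\frac32\eta^6n$.

Both $A_1^{-1}$ and $A_3$ have the law of $X_s$. By Lemma~\ref{l:compare}, the first pivot and the last nonpivot of $X_sF_y$ each move by at most a Poisson variable of mean $s$. This gives the first condition of regularity. By \eqref{e:hydro}, the number of pivots in $(z,y+w]$ is at most
\[
\frac{y+w-z}2+\frac{w^2}{4s}+\frac{(1-\nu)s}4+o(n)\le\frac{y+w-z}2+\Big(\frac{\eta^3}4+\frac{\eta^7}2+o(1)\Big)n ,
\]
which gives the second. Finally, (H4) follows from \eqref{e:sorted}, since $2+24\eta>2/\nu$.
\end{proof}

For a subspace $V$, let $W_y(V)$ be the projection of $V\cap F_y$ onto the coordinates in the window $(y,y+w]$. For $y\in\cY$ define
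\begin{align*}
\Delta_y^{1}&=\dim\big(W_y(A_1^{-1}F_y)\cap W_y(A_1'^{-1}F_y)\big),\\
\Delta_y^{3}&=\dim\big(W_y(A_3F_y)\cap W_y(A_3'F_y)\big).
\end{align*}
These depend only on the two short layers. The next lemma shows that they control $B\cap B'$.

\begin{lemma}\label{l:local}
If $\cH\cap\cH'$ holds and $\Delta_y^1,\Delta_y^3<j$ for all $y\in\cY$, then $\Omega\ge(1+\eta)n$.
\end{lemma}

\begin{proof}
Let $B_y$ consist of the elements of $B$ whose two components both vanish on $[1,y]$. It is the image under $v\mapsto(v_{[1,n]},(Xv)_{[1,n]})$ of
\[
U_y=\{v\in F_y:Xv\in F_y\}.
\]
Let $B_y^\circ\subseteq B_y$ be the image of
\[
U_y^\circ=\{v\in F_y:A_1v\in F_y,\ A_2A_1v\in F_y,\ Xv\in F_y\}.
\]
In $F_y$, the space $U_y$ has codimension $r_y(X)$, and $U_y^\circ$ has codimension at most $r_y(A_1)+r_y(A_2)+r_y(A_3)$. By (H2), $B_y^\circ$ has codimension at most $2\eta^6n$ in $B_y$. So $B_y^\circ\cap B_y'^\circ$ has codimension at most $4\eta^6n$ in $B_y\cap B_y'$.

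If $v\in U_y^\circ$, then $v\in A_1^{-1}F_y\cap F_y$ and $Xv\in A_3F_y\cap F_y$. Hence restricting both components to $(y,y+w]$ maps $B_y^\circ\cap B_y'^\circ$ into a space of dimension $\Delta_y^1+\Delta_y^3\le10\eta^3n$. The kernel of this restriction lies in $B_{y+w}\cap B'_{y+w}$. Therefore
\[
\dim(B_y\cap B_y')\le\dim(B_{y+w}\cap B_{y+w}')+(10\eta^3+4\eta^6)n .
\]
We have $B_0=B$, and $\dim B_y\le2w$ when $y>n-w$. Summing over $y\in\cY$ gives
\[
\dim(B\cap B')\le\frac nw(10\eta^3+4\eta^6)n+2w\le11\eta n .
\]
By (H1), $r_n(X)+r_n(X')\ge(1+12\eta)n$, and the lemma follows.
\end{proof}

We must bound the probability of a large $\Delta_y^1$ or $\Delta_y^3$ on the scale $q^{-cn^2}$, because \eqref{e:bad} requires the two copies to coincide. Lemma~\ref{l:point} reduces this to a transversality count for uniformly random points of Schubert cells.

\begin{lemma}\label{l:transverse}
Let $A,A'$ be products along the same fixed sequence of rings, with independent uniform multipliers, and put $V=AF_y$ and $V'=A'F_y$. The probability that $V$ and $V'$ are regular at $y$ and that $\dim(W_y(V)\cap W_y(V'))\ge j$ is at most
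\[
32^n\Big(\frac q{q-1}\Big)^{2n^2}q^{-j^2/4}.
\]
\end{lemma}

\begin{proof}
A regular subspace has one of at most $4^n$ pivot sets, and it has $\ell\le n^2$. By Lemma~\ref{l:point}, the law of $V$ restricted to any one of these pivot sets is at most $(q/(q-1))^{n^2}$ times the uniform law on subspaces with those pivots. It therefore suffices to prove the bound $2^nq^{-j^2/4}$ when $V$ and $V'$ are independent and uniform with prescribed regular pivot sets.

Label the window $1,\dots,w$, and let $S$ be the set of pivots of $V$ in the window. The echelon basis shows that $W=W_y(V)$ is uniform among the subspaces of $\F_q^w$ with pivot set $S$. Let $L$ be a fixed subspace with pivots $z_1<\dots<z_j$. We claim that
\begin{equation}\label{e:contain}
\P(L\subseteq W)\le\prod_{i=1}^jq^{-\frac12(w-z_i)+\frac12\eta^3n}.
\end{equation}
Invertible lower triangular matrices preserve the law of $W$ and act transitively on the subspaces with given pivots. So we may assume that $L$ is spanned by the standard basis vectors at $z_1,\dots,z_j$. Then $L\subseteq W$ requires that each $z_i$ lie in $S$, and that the free entries of the corresponding echelon vectors of $W$ vanish. By regularity, the $i$th of these vectors has at least $\frac12(w-z_i)-\frac12\eta^3n$ free entries. This proves \eqref{e:contain}.

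There are $\prod_iq^{w-z_i-(j-i)}$ subspaces $L$ with pivots $z_1,\dots,z_j$. By \eqref{e:contain} and independence, the expected number of them contained in both $W$ and $W'$ is at most
\[
q^{\eta^3nj-j(j-1)/2}\le q^{j^2/5-j(j-1)/2}\le q^{-j^2/4}.
\]
Summing over the at most $2^n$ choices of $z_1,\dots,z_j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:large}]
By Lemma~\ref{l:good}, we only need to verify \eqref{e:bad}. By Lemma~\ref{l:local}, on the event in \eqref{e:bad} we have $\Delta_y^1\ge j$ or $\Delta_y^3\ge j$ for some $y\in\cY$.

Fix $y$ and consider the first possibility. Given $\cT$, Lemma~\ref{l:transverse} bounds the probability that $\Delta_y^1\ge j$ and that $A_1^{-1}F_y$ and $A_1'^{-1}F_y$ are both regular. Now condition further on $A_1$ and on the whole second copy. The equation $X^{[1,n]}=X'^{[1,n]}$ then prescribes the value of $X_{s,T}^{[1,n]}$, whose multipliers are still uniform. By Lemma~\ref{l:point}, the probability that this equation and (H4) both hold is at most $(q-1)^{-\binom n2+n^{3/2}}$. The second possibility is treated in the same way, conditioning on $A_3$ and using $X_{0,T-s}^{[1,n]}$.

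Since $|G_n(q)|=q^{\binom n2}$, the left side of \eqref{e:bad} is at most
\[
2|\cY|\;32^n\,q^{n^{3/2}}\Big(\frac q{q-1}\Big)^{5n^2/2}q^{-j^2/4}.
\]
We have $j^2/4\ge6\eta^6n^2$. As $q\ge\eta^{-6}$ and $\log q\ge2$, we also have $q/(q-1)\le e^{2/q}\le q^{\eta^6}$. The bound is thus at most $q^{-3\eta^6n^2+O(n^{3/2})}$, which tends to $0$ uniformly in $q$ and in the ring times. Corollary~\ref{c:criterion} now applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The lower bound is proved as in Theorem~\ref{t:fixed}, with \eqref{e:gamma} replaced by the uniform bound $r_y(X_T)\le T/4+o(T)$ from \eqref{e:hydro}.

For the asymptotic upper bound, it suffices by passing to subsequences to consider $q$ fixed and $q\to\infty$. If $q\to\infty$, apply Proposition~\ref{p:large} with $\eta$ arbitrarily small. If $q\ge25^6$ is fixed, apply it with $\eta=q^{-1/6}$. In both cases \eqref{e:discUp} gives the claim. The finitely many remaining values of $q$ are covered by Theorem~\ref{t:fixed}, after enlarging $C$.

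Finally, Proposition~\ref{p:large} with $\eta=1/25$ and the proof of Theorem~\ref{t:fixed} give absolute constants $c$ and $n_0$ such that $\bar d_n(cn)\le1/8$ for all $n\ge n_0$ and all $q$. Since $\bar d_n$ is monotone in $n$ and $T$, we get $\bar d_n(cn_0n)\le1/8$ for all $n$ and $q$. By \eqref{e:discUp}, $\tmix(1/4)\le Cn^2$.
\end{proof}

\section{Proof of Theorem~\ref{t:profile}}

Let $k=\lfloor2n^2+2^{1/3}\theta n^{4/3}\rfloor$, and let $O\subseteq G_n(q)$ be the set of $g$ for which $\sigma_g$ is the reversal. Condition on the rows chosen in the first $k$ steps, and let $\mu$ be the conditional law of the walk. Call the sequence of rows \emph{complete} if it takes the $1$-shuffle from the identity to the reversal.

If the sequence is not complete, then $\mu(O)=0$ by Lemma~\ref{l:compare}. If it is complete, apply the lemma with $p=1-1/q$. The $p$-shuffle agrees with the $1$-shuffle except with probability $k/q\to0$, so $\mu(O)=1-o(1)$. By Lemma~\ref{l:point}, every $g\in O$ satisfies
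\[
\mu(g)\le(q-1)^{-\binom n2}=(1+o(1))\,\pi(g).
\]
Hence $\|\mu-\pi\|_\tv=o(1)$ for complete sequences. Such sequences exist, since $k\ge\binom n2$, so also $\pi(O)\to1$. It follows that
\[
d(k)=\P(\text{the sequence is not complete})+o(1).
\]

Let $\tau_n$ be the time at which the continuous time $1$-shuffle on $[1,n]$ reaches the reversal. Bufetov, Gorin and Romik~\cite{BGR} proved that $(\tau_n-2n)/(2n)^{1/3}$ converges in distribution to $F_{\mathrm{GOE}}$. The number of rings up to time $\tau_n$ is $n\tau_n+O(n)$ in probability, and this error is negligible on the scale $n^{4/3}$. So the probability above tends to $1-F_{\mathrm{GOE}}(\theta)$. \qed

\end{document}
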